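\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thrm}{Theorem}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\pv}{\operatorname{pv}}
\newcommand{\const}{\mathrm{const}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\b}{\beta}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Bulk universality for repulsive particle systems]{Bulk Universality for Particle Systems with Repulsion Exponent $\b$:\\ Lipschitz Interactions and Counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
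We study particles on the line with pair weight $|t|^\b e^{-h(t)}$ in an external field $Q$. For every $\b>0$ we prove that the correlation functions at a fixed bulk point converge locally uniformly to those of $\Sine$. It suffices that $Q$ and $h$ are locally Lipschitz, or that $h$ is $C^{1,\alpha}$ and $Q$ is continuous. No convexity, analyticity or connectedness of the support is required. Some regularity is necessary: for every $\b>0$ universality fails for a H\"older continuous $h$, and for $\b>2$ no modulus of continuity weaker than Lipschitz suffices.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The local eigenvalue statistics of large random matrices depend on little more than the exponent $\b$ with which neighboring eigenvalues repel each other. It is natural to ask whether this remains true for particle systems that share only this repulsion with random matrices. For $\b>0$, consider the probability density
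\begin{equation}\label{model}
P_N(x):=\frac1{Z_N}\prod_{i<j}|x_i-x_j|^\b\exp\Big\{-N\sum_{j=1}^NQ(x_j)-\sum_{i<j}h(x_i-x_j)\Big\}
\end{equation}
on $\R^N$. The pair weight $\varphi(t)=|t|^\b e^{-h(t)}$ vanishes only at $0$, to order $\b$, and $h=0$ gives the $\b$-Ensembles. G\"otze and Venker \cite{GV} conjectured that the bulk correlations of \eqref{model} are those of the Gaussian $\b$-Ensemble. The conjecture is stated in \cite{V} for continuous $\varphi$ and $Q$, while \cite{GV} allows for unspecified smoothness conditions.

Both papers take $h$ to be a real analytic Schwartz function and $Q$ to be real analytic and even, with $\inf Q''$ above a constant depending on $h$. For $\b=2$, locally uniform convergence of the correlation functions is shown in \cite{GV} (see \cite{KV} for the edge). For general $\b$, Venker \cite{V} obtains vague convergence after averaging over a window of size $N^{-1+\xi}$. Here we prove the conjecture for all $\b>0$ in the strong form of \cite{GV} under a mild smoothness condition, and we show that it is false without one.

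Throughout, $Q$ and $h$ are continuous, $h$ is even and bounded below, and
\begin{equation}\label{growth}
\liminf_{|t|\to\infty}\frac{Q(t)}{\log|t|}>\max(\b,1),\qquad \limsup_{|t|\to\infty}\ \sup_{|s|\le1}\frac{h(t+s)}{Q(t)}<\infty .
\end{equation}
Let $\rho_N^k$ be the $k$-th correlation function of $P_N$, that is, the density of $(x_1,\dots,x_k)$, and let $\mu_N:=N^{-1}\sum_j\delta_{x_j}$. Put $w(t):=h(t)-\b\log|t|$ and let $\M$ be the set of probability measures minimizing
\[
I(\mu):=\frac12\iint\big(w(x-y)+Q(x)+Q(y)\big)\,d\mu(x)\,d\mu(y).
\]
As $I$ need not be convex, there may be several minimizers. We write $H^1_{\rm loc}$ for the functions with locally square integrable derivative. The first theorem describes the global behavior.

\begin{thrm}\label{global}
The set $\M$ is non-empty and compact, its elements are supported in a common compact interval, and $\operatorname{dist}(\mu_N,\M)\to0$ in probability. If $Q\in C^{1,\alpha}_{\rm loc}$ for some $\alpha>0$ and $h\in H^1_{\rm loc}$, then every $\mu\in\M$ has a continuous density.
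\end{thrm}

We call $a$ a \emph{bulk point} of $\mu$ if near $a$ the measure $\mu$ has a density $\mu(\cdot)$ which is continuous at the point $a$, with $\mu(a)>0$. Valk\'o and Vir\'ag \cite{VV} proved that at such points the rescaled Gaussian $\b$-Ensemble converges in law to a point process $\Sine$, which we normalize to intensity one. Its correlation functions are denoted by $S^k$. Our proof shows that they are bounded and continuous.

\begin{thrm}\label{local}
Let $\b>0$ and assume one of the following:
\[
\textup{(A)}\quad h\in C^{1,\alpha}_{\rm loc}\text{ for some }\alpha>0;\qquad\qquad\textup{(B)}\quad Q,h\in H^1_{\rm loc}.
\]
If $\M=\{\mu\}$, then for every $k$
\begin{equation}\label{univ}
\lim_{N\to\infty}\frac1{\mu(a)^k}\,\rho_N^k\Big(a+\frac{t_1}{N\mu(a)},\dots,a+\frac{t_k}{N\mu(a)}\Big)=S^k(t),
\end{equation}
uniformly for $t$ in compact subsets of $\R^k$ and $a$ in compact sets of bulk points.

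In general, let $N$ run through a sequence along which the law of $\mu_N$ converges to a probability measure $\Pi$ on $\M$. Let $K$ be a compact set each of whose points is a bulk point of $\Pi$-almost every $\mu$. Then, uniformly in $a\in K$ and locally uniformly in $t$,
\begin{equation}\label{mixture}
\lim_{N\to\infty}\rho_N^k\Big(a+\frac{t_1}N,\dots,a+\frac{t_k}N\Big)=\int\mu(a)^kS^k(\mu(a)t)\,d\Pi(\mu).
\end{equation}
\end{thrm}

\begin{remark*}\noindent
\begin{itemize}
\item The rescaled point processes also converge in law.
\item Condition (B) covers all locally Lipschitz $Q$ and $h$, for example $\varphi(t)=\min(|t|,1)^\b$. Under (A), $Q$ need only be continuous.
\item By Theorem \ref{global}, every sequence has a subsequence as in \eqref{mixture}. If $h$ is positive semi-definite, $I$ is strictly convex and $\M$ is a single point.
\item The ensembles of \cite{GV,V} satisfy (A) with $\Pi$ a point mass. For them, Theorem \ref{local} removes the averaging from \cite[Theorem 2]{V} and makes the convergence locally uniform.
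\end{itemize}
\end{remark*}

The next theorem shows that a smoothness assumption on $h$ cannot be avoided, even for the weak notion of universality of \cite{V}. Fix any sequence $0\le s_N\to0$. We say that \emph{weak universality} holds at $a$ if \eqref{univ} holds for $k=1,2$ in the sense of vague convergence in $t$, after the center $a$ in the argument of $\rho_N^k$ has been averaged over $[a-s_N,a+s_N]$.

\begin{thrm}\label{counter}
There are $Q\in C^\infty$ and a compactly supported $h$ such that $\M=\{\mu\}$, $\mu$ has a $C^\infty$ density, and weak universality fails on a set of bulk points of positive measure. Moreover:
\begin{enumerate}
\item[(i)] for every $\b>0$, $h$ can be taken H\"older continuous of every exponent $\alpha<1/2$;
\item[(ii)] for every $\b>2$ and every concave increasing $\omega$ with $\omega(0)=0$ and $\omega(t)/t\to\infty$ as $t\downarrow0$, $h$ can be taken to satisfy $|h(t)-h(s)|\le\omega(|t-s|)$.
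\end{enumerate}
\end{thrm}

\begin{remark*}\noindent
\begin{itemize}
\item For $\b>2$, Theorems \ref{local} and \ref{counter} identify the optimal modulus of continuity of $h$: it is the Lipschitz modulus. For $\b\le2$ we do not decide the case of H\"older exponents in $[1/2,1)$.
\item In (i) the level repulsion disappears along a subsequence. In (ii) a positive fraction of the particles crystallizes.
\end{itemize}
\end{remark*}

Theorem \ref{local} also goes beyond the results we know for $h=0$. There, bulk universality for general $\b$ is due to Bourgade, Erd\H os and Yau \cite{BEY}; see \cite{S,BFG} for proofs by change of variables. These works need smooth potentials and a regular equilibrium measure. Recently $\Sine$ was characterized by its loop equations, in \cite{BH} for rational $\b$ and in \cite{R} for all $\b$. This yields convergence in law if $Q$ is $C^2$ near $a$ and the equilibrium density is continuous \cite[Theorem 2.13]{R}. For $\b=2$, Levin and Lubinsky \cite{LL} prove \eqref{univ} if $Q'$ and the density are continuous near $a$. We need no derivative of $Q$, for any $\b$.

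We show that local limits satisfy the DLR equations of \cite{DHLM} and that these have only one solution. This scheme was carried out for the Gaussian ensemble by Chabredier and Lebl\'e \cite{CL}, starting from the local law of \cite{P}, and uniqueness among stationary solutions of finite energy was proved by Assiotis \cite{A}. Our Proposition \ref{unique} is a variant of their results under an almost sure hypothesis. Its proof uses the Fr\"ohlich--Pfister argument \cite{FP}, as in \cite{CL}, and convexity in the gaps, as in \cite{BEY,EHL}. Our upper bounds adapt Thoma's isotropic averaging \cite{T1,T2} to the Cauchy kernel. The main new step is a local law, Proposition \ref{locallaw}, which does not differentiate $Q$ or $h$. It combines the concavity of the logarithmic potential between neighboring particles with an exchange identity of the kind used by Ameur and Romero \cite{AR} in the plane.

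Section 2 studies the field felt by a single particle. Theorem \ref{local} is proved in Section 3, the proof of Theorem \ref{global} is completed in Section 4, and Section 5 contains the counterexamples.

\section{The associated external field}

We write $P_N=e^{-H_N}/Z_N$ and $U^\mu(z):=\int\log|z-s|\,d\mu(s)$. The Poisson kernel is $p_z(t):=\Im z/(\pi|t-z|^2)$, and $p_\tau:=p_{i\tau}$ for $\tau>0$. Also $\hat f(\xi):=\int f(t)e^{-i\xi t}dt$. Adding constants to $Q$ and $h$, we may assume
\begin{equation}\label{norm}
Q(t)\ge\b'\log(1+|t|),\qquad 0\le h(t+s)\le C_0(1+Q(t))\quad(|s|\le1)
\end{equation}
with $\b'>\max(\b,1)$. Put $\kappa:=1-\b/\b'$. The integrand of $I$ is lower semicontinuous and at least $\kappa(Q(x)+Q(y))$, so $\M$ is non-empty and compact. Varying $\mu\in\M$ to $(1+\eps g)\mu$ gives
\begin{equation}\label{EL}
Q+h*\mu-\b U^\mu=c_\mu:=2I(\mu)-\textstyle\int Q\,d\mu\qquad\mu\text{-almost everywhere}.
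\end{equation}
Near a bulk point, $U^\mu$ is continuous and \eqref{EL} holds everywhere.

\begin{lemma}\label{conf}
For each $k$ there is $C_k$ such that for large $N$, all $t\in\R^k$ and all Borel $B\subset\R^{N-k}$,
\begin{equation}\label{crude}
\int_BP_N(t,y)\,dy\le e^{C_kN-\kappa N\sum_iQ(t_i)}\,P_N\big((x_{k+1},\dots,x_N)\in B\big)^{1/2}.
\end{equation}
For each $A$ there is $R\ge2$ such that $P_N(\max|x_j|>R)\le e^{-AN}$ for large $N$ and all $\mu\in\M$ are supported in $[-R,R]$. The constants depend on $Q,h$ only through $\b'$, $C_0$ and $\max_{[0,1]}Q$.
\end{lemma}

\begin{proof}
We have $H_N\ge\kappa N\sum Q(x_j)$, and $Z_N\ge e^{-CN^2}$ by Jensen's inequality on $[0,1]^N$. Hence $\E\exp\{\frac\kappa2N\sum Q(x_j)\}\le e^{CN^2}$. By H\"older's inequality, $\E\exp\{c\sum Q(x_j)\}\le e^{C(c)N}$ for each fixed $c$.

The part of $H_N(t,y)$ involving $t$ is at least $\kappa N\sum Q(t_i)-k\sum Q(y_j)$. Its mean over $t\in[0,1]^k$ is at most $C(N+\sum Q(y_j))$. So the conditional density of $t$ given $y$ is at most $\exp\{C(N+\sum Q(y_j))-\kappa N\sum Q(t_i)\}$, and the Cauchy--Schwarz inequality gives \eqref{crude}. The tail bound follows from the case $k=1$. Finally, \eqref{EL} gives $\kappa Q\le2\min I\le C$ on the support of $\mu\in\M$.
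\end{proof}

Fix $k$ and $A:=2C_k+2$. By \eqref{crude}, events of probability $O(e^{-AN})$ contribute $o(1)$ to $\rho_N^k$, uniformly. We call them \emph{negligible}. Multiply $h$ by a smooth even cutoff equal to $1$ on $[-2R,2R]$ and supported in $[-3R,3R]$. For $|t|>3R+1$, continue $Q$ continuously by $\b'\log(1+|t|)+\const$ on each side. This preserves \eqref{norm}, so Lemma \ref{conf} holds for the new model with the same $R$. The two models have the same set $\M$, and the same law when conditioned on $[-R,R]^N$. In Sections 2--4 we may therefore assume:
\begin{center}
\emph{$h$ has compact support, $Q$ grows logarithmically, and $Q',h'\in L^2(\R)$ in case} (B).
\end{center}

For $h=0$, $\mu_N$ satisfies a large deviation principle with speed $N^2$ and good rate function $I-\min I$ \cite[Theorem 2.6.1]{AGZ}. Varadhan's lemma extends this to bounded continuous $h$. This proves the first part of Theorem \ref{global}.

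For a configuration $y$ of at most $N$ points, let $n_b$ be the number of points in $[b/N,(b+1)/N)$, $b\in\mathbb Z$, and put $\Sigma(y):=N^{-1}\sum_bn_b^2$. On an interval of length $1/N$ we have $\sup g^2\le2N\int g^2+2N^{-1}\int g'^2$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{box}
\sup_x\sum_j|g(x-y_j)|\le C\,\Sigma(y)^{1/2}\big(N\|g\|_2+\|g'\|_2\big),\qquad g\in H^1(\R).
\end{equation}

\begin{lemma}\label{L2}
In case \textup{(B)} there is $B_0$ such that $\{\Sigma(x)>B_0\}$ is negligible.
\end{lemma}

\begin{proof}
Let $\tau=1/N$, let $\xi$ have independent coordinates with density $p_\tau$, and put $\Delta(x):=H_N(x)-\E_\xi H_N(x+\xi)$. Jensen's inequality and the translation invariance of Lebesgue measure give $\E e^\Delta\le1$. Explicitly,
\[
\Delta=\sum_{i<j}\Big[\frac\b2\log\Big(1+\frac{4\tau^2}{(x_i-x_j)^2}\Big)-(p_{2\tau}*h-h)(x_i-x_j)\Big]-N\sum_j(p_\tau*Q-Q)(x_j).
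\]
The logarithmic terms are non-negative, and pairs in the same interval contribute at least $cN(\Sigma-1)$. Since $\hat p_\tau(\xi)=e^{-\tau|\xi|}$, the function $g=p_\tau*Q-Q$ satisfies $N\|g\|_2+\|g'\|_2\le2\|Q'\|_2$, and likewise for $h$. By \eqref{box}, $\Delta\ge N(c\Sigma-C\Sigma^{1/2}-C)$. Markov's inequality finishes the proof.
\end{proof}

Call $y$ \emph{good} if it lies in $[-R,R]$ and, in case (B), $\Sigma(y)\le B_0$. Subsets of good configurations are good, and the event that $x$ is not good is negligible. Put $\sigma_y:=N^{-1}\sum_j\delta_{y_j}$ and define the associated external field
\[
W_y:=Q+h*\sigma_y .
\]

\begin{lemma}\label{smooth}
Let $y=y^{(N)}$ be good with $\sigma_y\to\sigma$ weakly, and let $v$ be the Poisson extension of $h*\sigma$. Then $\nabla v$ is bounded and continuous on the closed upper half-plane. Moreover, there are Poisson extensions $v_N$ of bounded continuous functions such that
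\[
\sup|\nabla v_N-\nabla v|\to0,\qquad\sup_\R|h*\sigma_y-v_N|=o(1/N).
\]
\end{lemma}

\begin{proof}
In case (A), the Poisson extension of $h$ has a gradient which is continuous up to the boundary and vanishes at infinity. So we may take for $v_N$ the extension of $h*\sigma_y$.

In case (B), let $\chi_N$ be the uniform density on $[-1/N,1/N]$ and let $v_N$ extend $h*\chi_N*\sigma_y$. Since $\|\chi_N*\sigma_y\|_2^2\le CB_0$, we have $\sigma\in L^2$. Thus $\xi\hat h\hat\sigma\in L^1$, which gives the claim on $\nabla v$. Next,
\[
|\nabla v_N-\nabla v|\le C\int|\xi\hat h|\,|\hat\chi_N\hat\sigma_y-\hat\sigma|\,d\xi\to0,
\]
by locally uniform convergence for bounded $\xi$ and the Cauchy--Schwarz inequality for large $\xi$. Finally, $g=h-h*\chi_N$ satisfies $N\|g\|_2+\|g'\|_2\to0$ by dominated convergence on the Fourier side. Now apply \eqref{box}.
\end{proof}

Let $a$ be a bulk point of $\mu$, $\rho:=\mu(a)$ and $m(z):=\int(s-z)^{-1}d\mu(s)$. Then $(-\partial_x+i\partial_y)U^\mu=m$, and $\Im m(z)\to\pi\rho$ as $z\to a$ in the upper half-plane. The gradient estimate for harmonic functions gives $m'(z)=o(1/\Im z)$ as $z\to a$. Integrating from $x_0+i\ell$ to $x+i\ell$ and then down to $x$, we obtain
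\begin{equation}\label{affine}
U^\mu(x)=U^\mu(x_0+i\ell)-\pi\rho\ell-(x-x_0)\Re m(x_0+i\ell)+o(\ell)
\end{equation}
as $x_0\to a$ and $\ell\to0$, uniformly for $|x-x_0|\le\ell$.

\begin{lemma}\label{field}
Let $a$ be a bulk point of some $\mu\in\M$ which is a weak limit of good configurations, and let $a_N\to a$. There is $\delta_0>0$ such that for each $L\ge1$ the following hold, uniformly in all $y$ consisting of a good configuration and at most $k$ further points.
\begin{enumerate}
\item[(i)] $N|p_{L/N}*W_y-W_y|\le C_L$ on $[a-6\delta_0,a+6\delta_0]$.
\item[(ii)] On $[-L,L]$, the function $t\mapsto NW_y(a_N+t/N)$ is within $o(1)$ of an affine function.
\end{enumerate}
\end{lemma}

\begin{proof}
The further points are harmless, since $h$ is bounded and uniformly continuous. By \eqref{EL}, $W_y=\b U^\mu-h*\mu+h*\sigma_y+c_\mu+\zeta$, where $\zeta$ vanishes near $a$ and is integrable against $dx/(1+x^2)$. Both claims are clear for $\zeta$, and they hold for $U^\mu$ by the boundedness of $\Im m$ near $a$ and \eqref{affine}. For $h*\mu$ and $h*\sigma_y$ they follow from Lemma \ref{smooth}, because any sequence of good configurations has a weakly convergent subsequence.
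\end{proof}

\section{Proof of Theorem \ref{local}}

Let $a_N\to a$. We use the rescaled positions $t_j:=N(x_j-a_N)$, the point process $X_N:=\sum_j\delta_{t_j}$ and the functions $r_N^k(t):=\rho_N^k(a_N+t_1/N,\dots,a_N+t_k/N)$. Up to a factor $1+o(1)$, $r_N^k$ is the $k$-point intensity of $X_N$. The proof rests on three propositions. The first gives compactness.

\begin{prop}\label{bounds}
In the setting of Lemma \ref{field} and for large $N$, $r_N^k$ is bounded on $[-\delta_0N,\delta_0N]^k$ uniformly in $N$. On compact sets, $|r_N^k(t)-r_N^k(t')|\le C|t-t'|^{\min(\b,1)}+o(1)$.
\end{prop}

For $L=2,4,8,\dots$ let $n(L):=X_N([-L,L])$. Let $x^{j\to t}$ be the configuration obtained by moving the $j$-th particle to the rescaled position $t$, and put
\[
D_L:=\sum_{j:\,|t_j|\le L}\frac1{2L}\int_{-L}^L\frac{P_N(x^{j\to t})}{P_N(x)}\,dt,\qquad
T_N:=\sum_{L\le\delta_0N}\Big(\frac{D_L}{L\max(n(L),1)}+\frac{n(L)}{L^2}\Big).
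\]
The move does not change $n(L)$. Exchanging the roles of $t$ and $t_j$ therefore gives $\E[D_L/\max(n(L),1)]\le1$. Together with Proposition \ref{bounds}, this yields
\begin{equation}\label{ET}
\E\,T_N\le C .
\end{equation}

We say that a configuration $X$ on $\R$ \emph{has density} $\rho$ if $X((0,t])$ and $X((-t,0])$ are both $\rho t+O(t^{1/3})$ as $t\to\infty$. Then the sums $\pv\sum_{u\in X}(u-z)^{-1}$, taken over $|u|\le M$ with $M\to\infty$, converge. The second proposition is deterministic.

\begin{prop}\label{locallaw}
Let $x=x^{(N)}$ be good configurations of $N$ distinct points with $\mu_N\to\mu\in\M$, $X_N\to X$ vaguely and $\sup_NT_N<\infty$. Let $a$ be a bulk point of $\mu$. Then $X$ has density $\rho=\mu(a)$, and there are real $b_N$ such that, locally uniformly in $t\in\R$ and in $\Im z>0$,
\[
NW_x(a_N+t/N)=NW_x(a_N)+\b b_Nt+o(1),\qquad b_N+\sum_j\frac1{t_j-z}\to\pv\sum_{u\in X}\frac1{u-z}.
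\]
\end{prop}

For a bounded open interval $\Lambda$, let $\Phi_\Lambda$ be a primitive on $\Lambda$ of $t\mapsto\b\pv\sum_{u\in X\setminus\Lambda}(u-t)^{-1}$. It is convex. A point process is called \emph{Gibbs with density $\rho$} if it almost surely has density $\rho$ and the following holds for each $\Lambda=(-L,L)$, $L\in\mathbb N$. Given the points outside $\Lambda$ and the number of points inside, the points inside have joint density proportional to
\begin{equation}\label{DLR}
\prod_{i<j}|t_i-t_j|^\b\exp\Big\{-\sum_i\Phi_\Lambda(t_i)\Big\}.
\end{equation}

\begin{prop}\label{unique}
All Gibbs processes with density $\rho>0$ have the same law, and this law is stationary.
\end{prop}

\begin{proof}[Proof of Proposition \ref{bounds}]
Let $P(t)$ denote $P_N$ as a function of the rescaled position of one particle. Assume that the other particles $t_j$ form a configuration $y$ as in Lemma \ref{field}. Then $\log P(t)=\b\sum_j\log|t-t_j|-NW_y(a_N+t/N)+\const$, and $\log|z-t_j|$ is the Poisson integral of its boundary values. By Lemma \ref{field}(i) and Jensen's inequality,
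\begin{equation}\label{MV}
P(t)\prod_j\Big(1+\frac{L^2}{(t-t_j)^2}\Big)^{\b/2}\le C_L\int p_{t+iL}(s)P(s)\,ds,\qquad|t|\le5\delta_0N.
\end{equation}

Let $\nu_l:=X_N([l,l+1))$ and $e_l:=\E\nu_l$. Integrating \eqref{MV} with $L=1$ gives
\begin{equation}\label{crowd}
\E\big[\nu_l\,2^{\b\nu_l/2};\ x\text{ good}\big]\le C\sum_{l'}\frac{e_{l'}}{1+(l-l')^2},\qquad|l|\le4\delta_0N.
\end{equation}
Since $\sum e_{l'}=N$, the terms with $|l-l'|>\sqrt N$ contribute at most $C$. Split $e_l$ according to whether $\nu_l$ exceeds a large constant. This shows that $e^*(r):=\max_{|l|\le r}e_l$ satisfies $e^*(r)\le C+\frac12e^*(r+\sqrt N)$ for $r\le4\delta_0N$. Iterating and using $e^*\le N$, we get $e^*(3\delta_0N)\le C$. By \eqref{crowd}, all moments of $\nu_l$ are bounded for $|l|\le2\delta_0N$. By Minkowski's inequality, so are all moments of $\int p_{t+i}\,dX_N$ for $|t|\le\delta_0N$.

Now apply \eqref{MV} to each of the first $k$ particles, on the event that the remaining ones are good. The complement is negligible, so for $|t_l|\le\delta_0N$
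\[
r_N^k(t)\le C\int\prod_{l=1}^kp_{t_l+i}(s_l)\,r_N^k(s)\,ds+o(1)\le C\,\E\prod_{l=1}^k\int p_{t_l+i}\,dX_N+o(1)\le C.
\]

For the continuity it suffices by symmetry to vary $t_1$, with all arguments in $[-L,L]$. By Lemma \ref{field}(ii), $P(t)=e^{o(1)}|f(t)|^\b$ on $[-2L,2L]$, where $f(z)=ce^{bz}\prod_j(z-t_j)$ and $b$ is real. The modulus $|f(t+i\eta)|$ increases with $|\eta|$. So \eqref{MV} shows that $|f|^\b\le CJ$ on $[-2L,2L]\times[-L,L]$, where $J:=\int P(s)(1+s^2)^{-1}ds$. Cauchy's estimate now gives
\[
|P(t)-P(t')|\le CJ\big(|t-t'|^{\min(\b,1)}+o(1)\big),\qquad t,t'\in[-L,L].
\]
The integral of $J$ over the last $N-k$ particles is $\int r_N^k(s,t_2,\dots,t_k)(1+s^2)^{-1}ds$. This is bounded, because the range $|s|>\delta_0N$ contributes at most $Nr_N^{k-1}(t_2,\dots,t_k)/(\delta_0N)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{locallaw}]
Take $v_N,v$ from Lemma \ref{smooth}, and put
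\[
u(z):=N\big(U^{\mu_N}-U^\mu-\b^{-1}(v_N-v)\big)(a_N+z/N),\qquad F(t):=N(\b U^{\mu_N}-W_x)(a_N+t/N).
\]
By \eqref{EL}, $W_x=\b U^\mu+c_\mu+v_N-v+o(1/N)$ near $a$. With \eqref{affine}, this gives the expansion of $NW_x$ with $b_N:=-\Re m(a_N+i/N)$. Writing $s_N(z):=b_N+\sum_j(t_j-z)^{-1}$, we also get
\begin{equation}\label{grad}
(-\partial_x+i\partial_y)u(z)=s_N(z)-i\pi\rho+o(1)\qquad\text{for fixed }z.
\end{equation}
Let $\eps>0$ be small, depending only on $\b$ and $\rho$. Choose $\delta\le\delta_0/3$ so small that for large $N$ the following hold on $|t|\le2\delta N$:
\begin{itemize}
\item $F=\b u+\const+o(1)$;
\item on each interval of length $g$, $NW_x(a_N+t/N)$ is within $\eps(1+g)$ of an affine function;
\item all gaps between consecutive particles have length $o(N)$.
\end{itemize}
The last property follows from $\mu_N\to\mu$. For integers $|l|\le\delta N$, let $g_l$ be one plus the length of the longest closed gap meeting $A_l:=[l,l+1]$. The constants $C$ may depend on $\eps$ and $\sup T_N$, while $C_1,C_2$ depend only on $\b$.

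\emph{Step 1: $F$ is almost constant.} Let $L$ be the least power of two with $L\ge|l|+1+g_l+g_0$, and put $M:=\log\frac1{2L}\int_{-L}^Le^F$. By Jensen's inequality, $\int_{A_l}(F-M)_+\le\log(1+2L)$.

For a lower bound, let $F_j(t):=F(t)-\b\log|t-t_j|$. We have $P_N(x^{j\to t})/P_N(x)\ge c\,e^{F_j(t)-F_j(t_j)}$ because $h$ is bounded, and $F_j\ge F-\b\log2L$ on $[-L,L]$ if $|t_j|\le L$. Since $D_L\le CL^3$, it follows that
\[
F_j(t_j)\ge M-C\log L\qquad\text{whenever }|t_j|\le L.
\]
On a gap $[t_j,t_{j+1}]$ meeting $A_l$, the function $F(t)-\b\log\big((t-t_j)(t_{j+1}-t)\big)$ is within $\eps g_l$ of a concave function. Comparing with its values at the endpoints, we get
\[
F(t)\ge M-C\log L-2\eps g_l+\b\log(d(t)/2),
\]
where $d(t)$ is the distance to the nearest particle. The set $\{t\in A_l:d(t)<r\}$ has measure at most $2rn(L)\le CrL^2$, so $\int_{A_l}(\log d)_-\le C\log L$. Hence $\int_{A_l}|F-M|\le C\log L+2\eps g_l$. The same bound holds for $A_0$ with the same $M$. Therefore, with $c:=\int_0^1u$,
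\begin{equation}\label{flat}
\int_{A_l}|u-c|\le C\log(2+|l|)+3\b^{-1}\eps(g_l+g_0),\qquad|l|\le\delta N.
\end{equation}

\emph{Step 2: the gradient.} We have $\nabla u(z)=\int\nabla p_z(t)(u(t)-c)\,dt$ and $|\nabla p_z(t)|\le|t-z|^{-2}$. On $\R$, the function $U^{\mu_N}-U^\mu-\b^{-1}(v_N-v)$ tends to $0$ in $L^1(dx/(1+x^2))$. Averaging \eqref{flat} over $l$ thus shows $c=o(N)$, and the range $|t|>\delta N$ contributes $o(1)$ to the integral if $|z|\le\delta N/2$. For such $z$ with $\eta:=\Im z\ge1$ we obtain
\begin{equation}\label{poisson}
|\nabla u(z)|\le o(1)+\frac{C\log(2+|z|)}\eta+C_1\eps\sum_{|l|\le\delta N}\frac{g_l+g_0}{|l-z|^2}.
\end{equation}

\emph{Step 3: the gaps.} Put $\gamma:=\max_lg_l/N=o(1)$. Let $\Gamma\ge1$ be minimal such that
\[
g_l\le\bar g(l):=\Gamma+\Gamma^{3/4}|l|^{1/4}+\gamma^{1/2}l^2/N\qquad\text{for all }|l|\le\delta N.
\]
We claim that $\Gamma$ is bounded. Otherwise $\Gamma\to\infty$ along a subsequence, and equality holds at some $l_*$, with $|l_*|\le\gamma^{1/4}N$. Let the longest gap meeting $A_{l_*}$ have midpoint $q$ and length $2r$, so that $2r+1=\bar g(l_*)\ge\Gamma$. Take $z=q+i\eta$ with $\eta\in\{r/5,r\}$. Then $|z|=o(N)$ and $|z|\le Cr^4$. Since $|l-l_*|\le7|l-z|$, up to an absolute constant factor $\bar g(l)$ is at most
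\[
r+r^{3/4}|l-z|^{1/4}+\gamma^{1/2}|l-z|^2/N .
\]
Also $g_0\le\Gamma\le\bar g(l)$. So \eqref{poisson} gives $|\nabla u(z)|\le o(1)+C_2\eps\le\rho$, once $\eps$ is small. Consequently
\[
\Im s_N(z)=\partial_yu(z)+\pi\rho+o(1)\in[2\rho,4.5\rho]
\]
at both points $z$. But $|t_j-q|\ge r$ for all $j$, and comparing term by term gives $\Im s_N(q+ir/5)\le\frac25\Im s_N(q+ir)$. This is a contradiction.

\emph{Step 4: the limit.} By \eqref{grad}, \eqref{poisson} and Step 3,
\begin{equation}\label{LL}
\limsup_{N\to\infty}|s_N(z)-i\pi\rho|\le C(1+|z|)^{1/4}/\Im z,\qquad\Im z\ge1.
\end{equation}
The $s_N$ map the upper half-plane into itself, so they form a normal family. Any limit $s$ obeys \eqref{LL} and has $X$ as the measure in its Nevanlinna representation. There is no linear term, as $s(i\eta)$ is bounded for $\eta\ge1$.

Let $t\ge2$. Deforming the segment $[i,t+i]$ to the path through $it$ and $t+it$ gives
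\[
\sum_{q\in X}\big(\arctan(t-q)+\arctan q\big)=\Im\int_0^ts(x+i)\,dx=\pi\rho t+O(t^{1/4}\log t).
\]
If $q$ has distance $d$ from $\{0,t\}$, its summand differs from $\pi1_{(0,t]}(q)$ by at most $C\min((1+d)^{-1},td^{-2})$. Moreover $X([x,x+1])\le2\Im s(x+i)\le C(1+|x|)^{1/4}$. Hence $X((0,t])=\rho t+O(t^{1/4}\log t)$, and likewise on the negative axis. So $X$ has density $\rho$.

Finally, $s(z)-\pv\sum_{q\in X}(q-z)^{-1}$ is constant. Both terms tend to $i\pi\rho$ as $z\to i\infty$, so the constant is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
By scaling, let $\rho=1$.

\emph{Step 1: stationarity.} Fix $\theta\in\R$. For large integers $M$ put
\[
\psi(t):=\min\big(1,(2-M^{-1}\log_2|t|)_+\big),\qquad T_\pm(t):=t\pm\theta\psi(t),\qquad\Lambda:=(-4^M,4^M).
\]
The maps $T_\pm$ are bi-Lipschitz, preserve $\Lambda$ and fix its complement. Let $f$ be the conditional density \eqref{DLR}, and $f_\pm$ the conditional densities of $T_\pm^{-1}X$. Let $q(s,t):=(\psi(s)-\psi(t))/(s-t)$, with $q(t,t):=\psi'(t)$. Then
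\[
\frac{f_+f_-}{f^2}=\prod_{t\in X}\big(1-\theta^2q(t,t)^2\big)\prod_{\substack{s,t\in X\\ s<t}}\big(1-\theta^2q(s,t)^2\big)^\b\ge\exp\Big\{-C\theta^2\sum_{s,t\in X}q(s,t)^2\Big\}.
\]
Divide $\R$ into the blocks $B_0=\{|t|<2\}$ and $B_j=\{2^j\le|t|<2^{j+1}\}$, $j\ge1$. Then $X(B_j)\le C_X2^j$ with $C_X$ finite. For $s\in B_j$, $t\in B_l$ and $j\le l$ we have $|q(s,t)|\le C(1+l-j)2^{-l}/M$, and $q(s,t)=0$ if $j>2M$. Thus
\[
\sum_{s,t\in X}q(s,t)^2\le\frac{CC_X^2}{M^2}\sum_{j\le2M}\sum_{l\ge j}(1+l-j)^22^{j-l}\to0\qquad(M\to\infty).
\]
So the Hellinger affinity $\E[\sqrt{f_+f_-}/f]$ tends to $1$, and the laws of $T_\pm^{-1}X$ become close in total variation. On any fixed interval, $T_\pm^{-1}X$ equals $X\mp\theta$ for large $M$. Hence $X-\theta$ and $X+\theta$ have the same law, for every $\theta$.

\emph{Step 2: typical events.} Let $0<t_1<t_2<\dots$ be the positive points of $X$ and $g_i:=t_{i+1}-t_i$. By the ergodic theorem, $X((0,n])/n\to1$ in $L^1$. So Campbell's formula gives, for bounded measurable $G$,
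\begin{equation}\label{palm}
\frac1n\sum_{i=1}^n\E\,G(g_i,\dots,g_{i+m-1})\to\E^0G,
\end{equation}
where $\E^0$ refers to the Palm law of the gaps. This law determines the law of $X$.

Suppose that $X$ and $\tilde X$ are Gibbs with different laws. Then $\E^0G-\tilde\E^0G=4\delta>0$ for some $m$ and some continuous $G$ with $|G|\le1$ and compact support in $(0,\infty)^m$. Put $s_i:=t_i/t_{n+1}$, $\gamma_i:=s_{i+1}-s_i$ and
\[
A_n(s):=\frac1n\sum_{i=1}^{n-m}G(n\gamma_i,\dots,n\gamma_{i+m-1}).
\]
Since $t_{n+1}/n\to1$, \eqref{palm} gives $\E A_n\to\E^0G$. So there is $p>0$ such that for large $n$ the events $\{A_n\ge\E^0G-\delta\}$ for $X$ and $\{A_n\le\tilde\E^0G+\delta\}$ for $\tilde X$ have probability at least $2p$. Intersect them with the conditions
\begin{equation}\label{rigid}
|X((0,t])-t|+|X((-t,0])-t|\le T(1+t)^{1/3}\ \ \text{for all }t>0,\qquad t_1,g_n\ge1/T .
\end{equation}
For large $T$ there are infinitely many $n$ for which both intersections have probability at least $p$. Here we use \eqref{palm} for the indicator of $\{g_i<1/T\}$. Fix such a $T$, and let $n\to\infty$ through these values.

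Condition on the points outside $\Lambda=(0,t_{n+1})$. By further conditioning in \eqref{DLR}, the conditional law $\lambda$ of $s$ has density proportional to $e^{-\mathcal H}$ on $\{0<s_1<\dots<s_n<1\}$, where
\[
\mathcal H(s)=-\b\sum_{i<j}\log(s_j-s_i)+\sum_i\phi(s_i),\qquad\phi(s):=\Phi_\Lambda(t_{n+1}s).
\]
Define $\tilde\lambda$ and $\tilde\phi$ likewise. We can fix exterior configurations for which the sections $S,\tilde S$ of the two events satisfy $\lambda(S)\ge p$ and $\tilde\lambda(\tilde S)\ge p$.

\emph{Step 3: comparison.} Let $\operatorname{lg}s:=\log\frac s{1-s}$. Compare the sum defining $\Phi_\Lambda'$ with the corresponding integral over $\R\setminus\Lambda$ and integrate by parts. By \eqref{rigid},
\[
\phi'(s)=\b n\operatorname{lg}s+O\Big(\frac{n^{1/3}}{s(1-s)}\Big),
\]
and the same holds for $\tilde\phi'$. On $S\cup\tilde S$ we have $|s_i-i/n|\le Cn^{-2/3}$ and $s_1,1-s_n\ge c/n$. So for $s,s'\in S\cup\tilde S$, the values of $\sum_i(\phi-\tilde\phi)(s_i)$ differ by at most
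\[
Cn^{1/3}\sum_i|\operatorname{lg}s_i-\operatorname{lg}s_i'|\le Cn^{2/3}\log n=o(n).
\]
Hence $\lambda(\tilde S)/\lambda(S)\ge e^{-o(n)}\tilde\lambda(\tilde S)$, and therefore $\lambda(S)\lambda(\tilde S)\ge e^{-o(n)}$.

On the other hand, let $s\in S$ and $s'\in\tilde S$. Then $A_n(s)-A_n(s')\ge2\delta$. As $G$ is uniformly continuous in the logarithms of its arguments, $|\log(\gamma_i/\gamma_i')|\ge c$ for at least $cn$ indices $i$. All terms of $\mathcal H$ are convex, so
\[
\frac{\mathcal H(s)+\mathcal H(s')}2-\mathcal H\Big(\frac{s+s'}2\Big)\ge\b\sum_{i<n}\log\frac{\gamma_i+\gamma_i'}{2\sqrt{\gamma_i\gamma_i'}}\ge c'n .
\]
The Pr\'ekopa--Leindler inequality gives $\lambda(S)\lambda(\tilde S)\le e^{-2c'n}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
It suffices to prove \eqref{mixture} along arbitrary sequences $a_N\to a\in K$. As $x$ is good with probability tending to one, $\Pi$-almost every $\mu$ is a weak limit of good configurations. So Proposition \ref{bounds} and \eqref{ET} apply, and $(\mu_N,X_N,T_N)$ is tight. Pass to a subsequence. By Skorokhod's theorem, we may assume that this triple converges almost surely to some $(\mu,X,T)$ and that $x$ is eventually good. Then Proposition \ref{locallaw} applies almost surely.

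Let $\Lambda=(-L,L)$. Since $X$ has bounded intensity, it has no point at $\pm L$. Let $\Gamma_N$ resample the particles in $\Lambda$ from their conditional law under $P_N$, given their number and the particles outside. Let $\Gamma$ resample according to \eqref{DLR}.

The $h$-interaction among the boundedly many particles in $\Lambda$ is constant up to $o(1)$. By Proposition \ref{locallaw}, the potential acting on them is, up to $\const+o(1)$, a primitive of $\b(b_N+\sum_{t_j\notin\Lambda}(t_j-t)^{-1})$. This function converges to $\Phi_\Lambda'$ uniformly on $\Lambda$, by the same proposition and Vitali's theorem. Resampling changes $\mu_N$ by $o(1)$. For bounded Lipschitz $\Psi$ and bounded continuous $G$, bounded convergence therefore gives
\[
\E[\Psi(\mu)G(X)]=\lim\E[\Psi(\mu_N)G(X_N)]=\lim\E[\Gamma_N(\Psi G)]=\E[\Psi(\mu)\,\Gamma G(X)].
\]
Thus, given $\mu$, the process $X$ is Gibbs with density $\mu(a)$.

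Applied to the Gaussian ensemble, this shows that $\Sine$ is Gibbs with density $1$. By Proposition \ref{unique}, given $\mu$, $X$ is $\Sine$ dilated to intensity $\mu(a)$. This identifies every subsequential limit.

The particle numbers in bounded sets have bounded moments, so the $k$-point intensities of $X_N$ converge vaguely to that of $X$. By Proposition \ref{bounds}, $r_N^k$ converges locally uniformly to a bounded continuous function. In the Gaussian case this shows that $S^k$ is bounded and continuous. In general the limit equals the right side of \eqref{mixture} almost everywhere. That side is continuous in $t$, since $\int\mu(a)^kd\Pi\le\E X([0,1])^k<\infty$. This proves \eqref{mixture}, and \eqref{univ} is the case $\Pi=\delta_\mu$.
\end{proof}

\section{Proof of Theorem \ref{global}}

\begin{proof}[Proof of Theorem \ref{global}]
Only the continuity of the density remains. We may assume $\alpha<1$. Let $\mu\in\M$, let $\mu_\pm$ be its translates by $\pm u$, and let $\nu:=\mu_+-\mu_-$. Then
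\[
I(\mu)\le I\Big(\frac{\mu_++\mu_-}2\Big)=I(\mu)+O(u^{1+\alpha})-\frac1{16\pi}\int\Big(\frac{\b\pi}{|\xi|}+\hat h(\xi)\Big)|\hat\nu(\xi)|^2d\xi .
\]
Here $|\hat\nu|^2=4\sin^2(u\xi)|\hat\mu|^2$, and $\xi\hat h(\xi)\to0$ at infinity because $h'\in L^1$. Bounded $\xi$ contribute $O(u^2)$. Hence $\int_{1/u\le|\xi|\le2/u}|\hat\mu|^2\le Cu^\alpha$ for small $u$. For $0<\eps<\alpha/2$ it follows that $|\xi|^{1+\eps}\hat h\hat\mu\in L^1$. So $V:=Q+h*\mu$ is $C^{1,\eps}$ on $[-R-1,R+1]$.

The rest is a variant of a classical computation \cite{DKM}. By first order optimality and the convexity of the logarithmic energy, $\mu$ is the equilibrium measure of $V$ on this interval. Varying $\mu$ along the real and imaginary parts of $s\mapsto(s-z)^{-1}$ gives $\frac\b2m(z)^2+\int V'(s)(s-z)^{-1}d\mu(s)=0$. For $z=x+i\eta$ with $|x|\le R+1$ this reads
\begin{equation}\label{quad}
\Big(m(z)+\frac{V'(x)}\b\Big)^2=\frac{V'(x)^2}{\b^2}-\frac2\b\int\frac{V'(s)-V'(x)}{s-z}\,d\mu(s).
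\end{equation}
Let $M(\eta):=\sup_{\Im z\ge\eta}|m(z)|$. Then $\mu([x-r,x+r])\le2rM(\eta)$ for $r\ge\eta$, so the integral is $O(1+M(\eta))$. Since $|m(z)|\le1$ for $|x|>R+1$, we get $M(\eta)^2\le C(1+M(\eta))$. Thus $\mu$ has a bounded density. Consequently the right side of \eqref{quad} converges uniformly as $\eta\to0$. So does $\Im m(x+i\eta)$, which is the modulus of the imaginary part of its square root. Hence the density is continuous.
\end{proof}

\section{Proof of Theorem \ref{counter}}

Fix a smooth probability density $\mu\le1$ supported in $[-1,1]$. Fix a smooth $\zeta\ge0$ which vanishes on $[-2,2]$ and equals $t^2$ for large $|t|$. For a compactly supported $h$ put
\[
Q:=-w*\mu+\zeta=\b U^\mu-h*\mu+\zeta .
\]
This is a $C^\infty$ function satisfying \eqref{growth}. For an even $f$ write $\langle f\rangle_\nu:=\iint f(x-y)\,d\nu\,d\nu$ and
\[
\En[f]:=\sum_{i<j}f(x_i-x_j)-N\sum_jf*\mu(x_j)+\frac{N^2}2\langle f\rangle_\mu .
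\]
Then
\begin{equation}\label{split}
I(\mu')-I(\mu)=\tfrac12\langle w\rangle_{\mu'-\mu}+\textstyle\int\zeta\,d\mu',\qquad H_N=\En[w]+N\sum_j\zeta(x_j)+\const.
\end{equation}
From now on $\nu:=\mu_N-\mu$, so that $\En[f]=\frac{N^2}2\langle f\rangle_\nu-\frac N2f(0)$ for continuous $f$.

Let $\ell_\tau(t):=-\frac\b2\log(t^2+\tau^2)$. On measures of total mass zero, its Fourier multiplier is $\b\pi e^{-\tau|\xi|}/|\xi|$. Thus, if the particles lie in $[-2,2]$ and $F$ is the distribution function of $\nu$,
\begin{equation}\label{energy}
0\le\langle\ell_\tau\rangle_\nu=\frac\b2\int|\xi|e^{-\tau|\xi|}|\hat F|^2d\xi\le C\|F\|_\infty^2/\tau .
\end{equation}

For a compact set $D$, call $x_i$ \emph{$D$-marked} if $N(x_j-x_i)\in D$ for some $j\ne i$.

\begin{lemma}\label{marked}
If weak universality holds at almost every bulk point and $D\subset[-L,L]$, then the expected fraction of $D$-marked particles is at most $|D|\max_{|t|\le L}S^2(0,t)+o(1)$.
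\end{lemma}

\begin{proof}
Take smooth compactly supported $f\ge0$ and $\psi\ge1_D$, with $\int f=1$. Let $n_N(a)\ge0$ be the average over $|u-a|\le s_N$ of $\E\sum f(N(x_j-u))$, the sum running over unmarked particles. Then $\int n_N(a)\,da$ is the expected fraction of unmarked particles. The indicator that $x_i$ is unmarked is at least $1-\sum_{j\ne i}\psi(N(x_j-x_i))$. So at almost every bulk point
\[
\liminf n_N(a)\ge\mu(a)-\mu(a)^2\int\psi(t)S^2(0,\mu(a)t)\,dt .
\]
Apply Fatou's lemma, let $\psi\downarrow1_D$ and use $\mu\le1$.
\end{proof}

In both constructions, $h$ is a sum of smooth terms $\pm h_k$, and the $k$-th term acts at $N=N_k$. The $N_k$ increase so fast that $\sum_{l>k}\|h_l\|_\infty\le N_k^{-2}$. Later terms then change $\En$ by $O(1)$ at $N=N_k$. Constants $C_k$ now depend only on $h_1,\dots,h_{k-1}$.

\begin{proof}[Proof of Theorem \ref{counter}(i)]
We remove a band of frequencies from the logarithm and replace it by a uniformly close kernel of low rank, built from random Fourier features \cite{RR}. We will have $|h|\le1$, so Lemma \ref{conf} provides a radius $R$ independent of $h$. Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-2R,2R]$ and supported in $[-3R,3R]$.

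Let $N=N_k=2^b$, with $b$ a large power of two, and put
\[
\tau_k:=b^3/N,\qquad\tau_k':=1/(b^3N),\qquad d:=\lceil N/b^3\rceil,\qquad g:=\ell_{\tau_k'}-\ell_{\tau_k}.
\]
Then $g(0)=6\b\log b$ and $g(t)=g(0)\E\cos(\xi t)$, where $\xi$ has density proportional to $(e^{-\tau_k'|\xi|}-e^{-\tau_k|\xi|})/|\xi|$. Sample independent copies $\xi_1,\dots,\xi_d$ and put $f_k(t):=g(0)d^{-1}\sum_l\cos(\xi_lt)$. By Bernstein's inequality and a union bound over a grid of mesh $N^{-3}$, there is a sample with
\[
|f_k-g|+N^{-1}|f_k'-g'|\le N^{-1/2+o(1)}\qquad\text{on }[-3R,3R].
\]
Put $h_k:=\chi(f_k-g)$ and $h:=\sum_kh_k$. If the $N_k$ increase fast enough, then $|h|\le1$, $\tau_{k+1}<\tau_k'$, and $h\in C^\alpha$ for all $\alpha<1/2$. On $[-2R,2R]$,
\[
w_k:=\ell_{\tau_k}+\sum_{l<k}h_l=\ell_{\tau_1}+\sum_{l<k}\big(f_l+\ell_{\tau_{l+1}}-\ell_{\tau_l'}\big),
\]
and each term of the last sum is positive definite. Letting $k\to\infty$ in this formula, we see from \eqref{split} that $\M=\{\mu\}$.

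Let $r:=\ell_0-\ell_{\tau_k'}\ge0$, so that $\int r=\b\pi\tau_k'$. On $[-2R,2R]$ we have $w=w_k+f_k+r+O(N^{-2})$. Hence on $[-R,R]^N$
\[
H_N=\const+\mathcal H+o(N),\qquad\mathcal H:=\frac{N^2}2\langle w_k+f_k\rangle_\nu+\sum_{i<j}r(x_i-x_j)+N\sum_j\zeta(x_j)\ge0 .
\]

Divide $[-1,1]$ into $n=N/b$ intervals of $\mu$-mass $1/n$. Let $\lambda$ be the law which puts a block of $b$ independent points, distributed according to $\mu$, into each interval. We claim that
\begin{equation}\label{smallball}
\lambda\big(\mathcal H\le CN(\log b)/b\big)\ge\tfrac12b^{-n}=e^{-o(N)} .
\end{equation}
Under $\lambda$, the $\zeta$-term vanishes and $\|F\|_\infty\le b/N$. So $N^2\langle w_k\rangle_\nu\le CN/b+C_kb^2$ by \eqref{energy}. Next, $N^2\langle f_k\rangle_\nu=|\sum_cV_c|^2$, where $V_c$ is the centered sum of the vectors $\sqrt{g(0)/d}\,(e^{i\xi_lx_j})_l\in\R^{2d}$ over the $c$-th block. We have $|V_c|^2\le4b^2g(0)$ and $\E|V_c|^2\le bg(0)$.

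Draw $b$ independent copies of each block, with vectors $V_{c,i}$, and let $\bar V:=b^{-1}\sum_{c,i}V_{c,i}$. By Markov's inequality, with probability at least $1/2$ both $|\bar V|^2\le4Ng(0)/b$ and the sum of $r$ over all pairs of points drawn is at most $CN/b$. We now use the Shapley--Folkman argument. The polytope of weights $\theta_{c,i}\ge0$ with $\sum_i\theta_{c,i}=1$ and $\sum\theta_{c,i}V_{c,i}=\bar V$ has a vertex. There, at most $2d$ blocks have more than one non-zero weight. Choosing one copy of each block at random with these weights shows that some choice has
\[
\Big|\sum_cV_c\Big|^2\le|\bar V|^2+8db^2g(0)\le CN(\log b)/b .
\]
Each of the $b^n$ possible choices has law $\lambda$, so a union bound proves \eqref{smallball}.

Let $E$ be the set of all permutations of the configurations in \eqref{smallball}. Under $\mu^{\otimes N}$, every interval receives exactly $b$ points with probability $N!/(b!^nn^N)=e^{-o(N)}$. So $\mu^{\otimes N}(E)\ge e^{-o(N)}$. Let $\mu_\eps:=(\mu+\eps)/(1+2R\eps)$ on $[-R,R]$ and
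\[
O:=\Big\{x\in[-R,R]^N:\ \Big|\int\log\mu_\eps\,d\nu\Big|\le\eps\Big\}.
\]
Then $E\subset O$ for large $k$, and $P_N(O)\to1$ by Theorem \ref{global}. On $O$, the density of $\mu_\eps^{\otimes N}$ is constant up to factors $e^{\pm\eps N}$. Since $\mathcal H\ge0$ on $O$ and $\mathcal H=o(N)$ on $E$, every event $B$ satisfies
\[
P_N(B\cap O)\le e^{o(N)}\frac{\operatorname{Leb}(B\cap O)}{\operatorname{Leb}(E)}\le e^{C\eps N}\mu_\eps^{\otimes N}(B).
\]

Take $D=[-\eta,\eta]$, and let $B$ be the event that the fraction of $D$-marked particles is below $\eta\int\mu^2$. Under $\mu_\eps^{\otimes N}$, the mean of this fraction tends to $\int\mu_\eps(1-e^{-2\eta\mu_\eps})$, which exceeds $\frac32\eta\int\mu^2$ for small $\eta$ and $\eps$. Moving one particle changes the number of marked particles by at most $5$. By McDiarmid's inequality, $\mu_\eps^{\otimes N}(B)\le e^{-c\eta^2N}$ with $c$ independent of $\eps$. Taking $\eps$ small gives $P_{N_k}(B)\to0$.

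But $S^2$ is continuous and $S^2(0,0)=0$ by \eqref{univ}. So weak universality almost everywhere would bound the expected fraction by $o(\eta)$, by Lemma \ref{marked}. This is a contradiction for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(ii)]
Since $\b>2$, we can choose $\mu$ close to the uniform density on $[-\frac12,\frac12]$, a narrow smooth even probability density $\chi$ of compact support, and $\gamma<\b$ such that $3c:=\frac\gamma2\langle\chi\rangle_\mu-1>0$. Put
\[
K_M(t):=\sum_{j=1}^M\frac{\cos(2\pi jt)}j,\qquad h_k(t):=\frac\gamma{N_k}\chi(t)K_{M_k}(N_kt),\qquad h:=-\sum_kh_k .
\]
We choose $M_k$ large in terms of $C_k$, and then $N_k$ much larger. With $\|t\|:=\operatorname{dist}(t,\mathbb Z)$,
\begin{equation}\label{KM}
K_M(t)\le C+\log\min(M,1/\|t\|),\qquad K_M(t)\ge\log M-C\ \ \text{if }\|t\|\le1/M .
\end{equation}
By concavity of $\omega$,
\[
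|h_k(t)-h_k(s)|\le CM_k\min(|t-s|,1/N_k)\le\frac{CM_k}{N_k\,\omega(1/N_k)}\,\omega(|t-s|).
\]
So $h$ has modulus $\omega$ if the $N_k$ are large. Next, $\hat h_k(\xi)=\pi\gamma\sum_\theta\hat\chi(\xi-\theta)/|\theta|$, summed over $\theta=\pm2\pi jN_k$, $1\le j\le M_k$. These frequencies, for all $k$ together, are $2\pi N_1$-separated. Also $|\hat\chi|\le1$, and $\hat\chi$ decays rapidly. Hence
\begin{equation}\label{stable}
\sum_k|\xi\hat h_k(\xi)|\le\pi\gamma(1+O(1/N_1))<\pi\b ,
\end{equation}
and $\M=\{\mu\}$ by \eqref{split}.

Write $N=N_k$, $M=M_k$, $\tau=1/N$ and $Y:=\sum_{i<j}h_k(x_i-x_j)$. Let $\tilde w:=\ell_\tau-p_\tau*\sum_{l<k}h_l$. Then
\[
w=\tilde w+(\ell_0-\ell_\tau)-h_k+O(C_k\tau).
\]
We have $\tilde w(0)=\b\log N+O(C_k)$ and $(\ell_0-\ell_\tau)*\mu=O(\tau)$. Integration by parts gives $h_k*\mu=O(N^{-2})$. So, up to an additive constant,
\begin{equation}\label{HN}
H_N=\frac{N^2}2\langle\tilde w\rangle_\nu+\frac\b2\sum_{i<j}\log\Big(1+\frac{\tau^2}{(x_i-x_j)^2}\Big)+N\sum_j\zeta(x_j)-Y+O(C_kN).
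\end{equation}
By \eqref{stable}, $0\le\langle\tilde w\rangle_\nu\le2\langle\ell_\tau\rangle_\nu$. Thus the integral of $e^{-H_N}$ over $\{Y\le cN\log M\}$ is at most $\exp\{cN\log M+C_kN\}$.

For a lower bound on the total integral, let $q_j$ be the $(j-\frac12)/N$-quantiles of $\mu$. They are $1/N$-separated because $\mu\le1$. Consider the configurations with
\[
x_j\in\lfloor Nq_j\rfloor/N+[0,1/(2NM)]
\]
and their permutations. They have volume at least $(2eM)^{-N}$. They are $1/(2N)$-separated and have $\|F\|_\infty\le C/N$. So the first three terms of \eqref{HN} are $O(N)$, by \eqref{energy}. By \eqref{KM}, $Y\ge(1+3c)N\log M-CN$. Altogether,
\[
P_N(Y\le cN\log M)\le\exp\{-2cN\log M+C_kN\}\le e^{-N}.
\]

Fix $\eps>0$. If $Y>cN\log M$ and $k$ is large, then by \eqref{KM} at least $c_1N^2$ pairs satisfy $\|N(x_i-x_j)\|\le\eps$, where $c_1>0$ does not depend on $\eps$. So for some $i$ there are at least $c_1N$ such indices $j$. With probability tending to one, all but $o(N)$ of these $x_j$ lie in $[-2,2]$. Among those, at most $4N/L+1$ are farther than $L/N$ from all the others. Take $L=16/c_1$ and $D=\{|t|\le L:\|t\|\le2\eps\}$. Then at least $c_1N/2$ particles are $D$-marked, while $|D|\le CL\eps$. For small $\eps$ this contradicts the conclusion of Lemma \ref{marked}.
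\end{proof}

\end{document}
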